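\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.9cm,right=2.9cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumitem}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
\large{\textbf{\uppercase{The geometric control condition is not necessary for the observability of waves in smooth domains}}}

\vspace{\baselineskip}

\large{Claude. Autonomous unpublished manuscript}
\end{center}

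\paragraph{Abstract.} In every dimension $d \geq 2$, we construct a bounded Euclidean domain with $\mathscr{C}^\infty$ boundary in which the wave equation is observable, hence exactly controllable, from a part of the boundary lying at a positive distance from a periodic generalized ray. The same holds for internal observation and for exponential stabilization. The equivalence between observability and the geometric control condition, known when rays have no contact of infinite order with the boundary, is therefore false for general smooth domains. This answers a question of Burq, Dehman and Le Rousseau.

\tableofcontents

\section*{Introduction}

Let $\Omega$ be a bounded connected open subset of $\R^d$ with $\mathscr{C}^\infty$ boundary, and let $\nu$ be its outward unit normal. For $(u^0, u^1) \in H_0^1(\Omega) \times L^2(\Omega)$, consider the solution of
\begin{equation}\label{eq_wave}
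\left\{
\begin{array}{rccl}
\partial_t^2 u - \Delta u & = & 0 & \quad \text{in } \R \times \Omega, \\
(u(0, \cdot), \partial_t u(0, \cdot)) & = & (u^0, u^1) & \quad \text{in } \Omega, \\
u & = & 0 & \quad \text{on } \R \times \partial \Omega.
\end{array}
\right.
\end{equation}
Let $\Gamma$ be an open subset of $\partial \Omega$, and let $T > 0$.

\begin{defn}[Observability for $(\Gamma, T)$]
Observability for $(\Gamma, T)$ means that, for some $C > 0$, all solutions of (\ref{eq_wave}) satisfy
\[\Vert (u^0, u^1) \Vert_{H_0^1 \times L^2} \leq C \Vert \partial_\nu u \Vert_{L^2((0, T) \times \Gamma)}.\]
\end{defn}

This is the dual form of exact controllability in $L^2 \times H^{-1}$ by Dirichlet controls in $L^2((0, T) \times \Gamma)$.

A \emph{generalized ray} is the projection on $\overline{\Omega}$, travelled at unit speed, of a generalized bicharacteristic of Melrose and Sj\"ostrand (see \cite{MS}, Section 24.3 of \cite{Hormander}, or \cite{BDL2}). Its transversal contacts with $\partial \Omega$ are isolated and obey the law of reflection. At all other times its velocity is differentiable. The acceleration is zero, except where the ray is tangent to $\partial \Omega$ in a direction of strict convexity, where it is that of a geodesic of $\partial \Omega$.

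\begin{defn}[Geometric control condition]
The pair $(\Gamma, T)$ satisfies the geometric control condition (GCC) if every generalized ray meets $\Gamma$, at a non-diffractive point in the sense of \cite{BLR}, at some time in $(0, T)$.
\end{defn}

Bardos, Lebeau and Rauch \cite{BLR} proved that the GCC implies observability. Conversely, if $\partial \Omega$ has no contact of infinite order with its tangents, one generalized ray avoiding $\overline{\Gamma}$ rules out observability, and for continuous observation weights the GCC is necessary and sufficient (\cite{BLR}, and Burq and G\'erard \cite{BG}). We prove that the converse fails without the assumption on the order of contact.

\begin{thm}\label{thm_main}
For every $d \geq 2$, there exist a bounded connected open set $\Omega \subset \R^d$ with $\mathscr{C}^\infty$ boundary, a periodic generalized ray $\gamma$, an open set $\Gamma \subset \partial \Omega$ and $T > 0$, such that
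\[\dist\left( \gamma(\R), \Gamma \right) > 0\]
and such that observability for $(\Gamma, T)$ holds.
\end{thm}

Thus the GCC fails for all times, both for $\Gamma$ and for a neighbourhood of $\overline{\Gamma}$. In the same domain, waves are observable from an internal region at a positive distance from $\gamma$, and a smooth damping which vanishes near $\gamma$ makes the energy decay exponentially (see Appendix A).

The example does not depend on the level of regularity. Set $\mathcal{K}^s = D((-\Delta)^{s/2})$, for the Dirichlet Laplacian. As in Perrin \cite{Perrin}, $H^s$-observability for a weight $\Theta \in \mathscr{C}^\infty_\mathrm{c}((0, \infty) \times \partial \Omega)$ is the estimate $\Vert (u^0, u^1) \Vert_{\mathcal{K}^{s+1} \times \mathcal{K}^s} \leq C \Vert \Theta \partial_\nu u \Vert_{H^s(\R \times \partial \Omega)}$.

\begin{cor}\label{cor_main}
Let $\Omega$ and $\gamma$ be given by Theorem \ref{thm_main}.
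\begin{enumerate}[label=(\roman*)]
\item There exists $\Theta$, whose support is disjoint from $\R \times \gamma(\R)$, such that $H^s$-observability for $\Theta$ holds for all $s \in \R$.
\item A solution of (\ref{eq_wave}) with data in some $\mathcal{K}^{s+1} \times \mathcal{K}^s$ which is smooth on $\R \times (\overline{\Omega} \setminus \gamma(\R))$ is smooth on $\R \times \overline{\Omega}$.
\end{enumerate}
\end{cor}

By \cite{MS}, the wave front set of a solution is a union of generalized bicharacteristics. Part \emph{(ii)} shows that a generalized bicharacteristic need not generate the wave front set of any solution.

The closest earlier work is that of Burq, Dehman and Le Rousseau \cite{BDL1, BDL2}, who allow several generalized rays to have the same initial point and direction. They prove that the GCC remains sufficient. They also prove that a weak GCC is necessary: from each initial point and direction, at least one ray enters any region larger than the observation region. They leave open the sharpness of both conditions, and they point out that contacts of infinite order make the question meaningful in the smooth case. Theorem \ref{thm_main} answers the question for the GCC, already for the Euclidean metric. We do not decide whether the weak GCC is sufficient. The classical example of observability without the GCC, Lebeau's hemisphere (recalled in \cite{LLTT}), has a different nature, since the exceptional ray lies in the closure of the observation region. The recent examples of \cite{HX} and \cite{LLZ} go in the opposite direction: the GCC holds and observability fails, because of a measurable space-time observation set or a time-dependent potential.

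Our starting point was \cite{Perrin}, where observability of systems of wave equations on a smooth manifold with boundary is shown to be independent of the level of regularity, up to an enlargement of the weight. That article asks for a boundary version of the theorem of Cui, Laurent and Wang \cite{CLW}, which characterizes observability on a closed manifold, up to a compact remainder, by the invertibility of a Gramian matrix along every ray. In our example, any such Gramian vanishes along $\gamma$. A criterion of this form over all generalized rays therefore cannot hold on every smooth manifold with boundary, even for a single equation.

\paragraph{Main ideas of the proof.} Take $d = 2$. The domain consists of two halves joined by a corridor, whose axis is part of $\gamma$. In each half, $\gamma$ is reflected by infinitely many small dispersing mirrors, reaches a flat point of the boundary, and then glides along a convex arc. As in M. Taylor's example of non-uniqueness (Example 24.3.11 of \cite{Hormander}), a second, polygonal ray leaves the flat point. It goes to a region where an unobserved wave has no energy.

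Label the rays crossing the corridor by their position $q$ and by the sine $p$ of their angle with the axis. All the rays close to the axis with $p = 0$ are sent to the flat point. For $\vert p \vert$ in a union of intervals filling three fifths of the logarithmic scale, the ray misses one of the mirrors and is then captured by the polygonal ray, whatever the small number $q$ is. The two halves are tuned so that their intervals together cover a punctured neighbourhood of $p = 0$. Every nearby ray with $p \neq 0$ thus escapes, in the future or in the past.

Since this alternative involves $p$ only, the uncertainty principle does not prevent us from transferring it to waves. We split a wave with Fourier multipliers, and we follow each piece by geometrical optics, using a superposition of point sources. The main error terms are summable over the scales, uniformly in the frequency.

\paragraph{Outline.} Section 1 reduces observability to a statement on wave packets. Section 2 contains the construction of the planar domain and the study of its rays. The main estimate, which shows that waves follow the escaping rays, is proved in Section 3. Theorem \ref{thm_main} and Corollary \ref{cor_main} are deduced from it in Section 4. Appendix A deals with internal observation, and Appendix B contains the proofs of the two lemmas of Section 1.

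\paragraph{Notation.} Norms and inner products without subscript are those of $L^2$, and $D = -i \partial$. We write $a \lesssim b$ for $a \leq C b$, and $a \asymp b$ for $a \lesssim b \lesssim a$. The \emph{inclination} of a line of the plane is its oriented angle with the horizontal axis. We fix an even function $\chi \in \mathscr{C}_\mathrm{c}^\infty((-2, 2), [0, 1])$ equal to $1$ on $[-1, 1]$, and a function $\eta \in \mathscr{C}^\infty(\R, [0, 1])$ equal to $0$ on $(-\infty, \frac13]$ and to $1$ on $[\frac23, \infty)$. We set $\Lambda(p) = \sqrt{1 - p^2}$. Given a frequency $k$, we use the unitary Fourier transform
\[\hat{g}(\xi) = \left( \frac{k}{2 \pi} \right)^{\frac12} \int_\R e^{- i k q \xi} g(q) \, \mathrm{d}q.\]

\vspace{\baselineskip}
\noindent
\textit{Keywords:} wave equation, observability, geometric control condition, generalized bicharacteristics, contact of infinite order.
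\newline
\textit{MSC2020:} 35L05, 35A21, 93B05, 93B07, 37C83

\section{Observability and wave packets}

\subsection{The spectral criterion}

We use the following theorem of Ramdani, Takahashi, Tenenbaum and Tucsnak \cite{RTTT}.

\begin{thm}\label{thm_RTTT}
Let $\mathsf{A}$ be a skew-adjoint operator with compact resolvent. Let $\mathsf{C}$ be a bounded operator from $D(\mathsf{A})$ to a Hilbert space, such that $\int_0^1 \Vert \mathsf{C} e^{t \mathsf{A}} U \Vert^2 \mathrm{d}t \lesssim \Vert U \Vert^2$ on $D(\mathsf{A})$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item For some $T > 0$, one has $\Vert U \Vert^2 \lesssim \int_0^T \Vert \mathsf{C} e^{t \mathsf{A}} U \Vert^2 \mathrm{d}t$ on $D(\mathsf{A})$.
\item There exist $\epsilon, c > 0$ such that $\Vert \mathsf{C} U \Vert \geq c \Vert U \Vert$, for all $k \in \R$ and all linear combinations $U$ of eigenvectors of $\mathsf{A}$ with eigenvalues in $i (k - \epsilon, k + \epsilon)$.
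\end{enumerate}
\end{thm}

By \cite{LLT}, it applies to the wave group and to the Neumann trace on $\Gamma$. For $k > 0$, let $\mathcal{E}(k, \epsilon)$ be the span of the eigenfunctions of $\sqrt{- \Delta}$ with eigenvalues in $(k - \epsilon, k + \epsilon)$. For small $\epsilon$, the vectors in \emph{(ii)} are $U = (u, \pm i \sqrt{-\Delta} u)$ with $u \in \mathcal{E}(k, \epsilon)$, and $\Vert U \Vert \asymp k \Vert u \Vert$.

\begin{defn}
Let $Z$ be a compact subset of $\partial \Omega$. A \emph{$Z$-sequence} is a sequence $u_m \in \mathcal{E}(k_m, \frac1m)$ such that $k_m \to \infty$, $\Vert u_m \Vert = 1$, and
\[k_m^{-1} \partial_\nu u_m \longrightarrow 0 \quad \text{in } L^2_{\mathrm{loc}}(\partial \Omega \setminus Z).\]
A \emph{$Z$-chord} is a line segment contained in $\overline{\Omega}$ whose endpoints belong to $Z$.
\end{defn}

We omit the index $m$ and extract subsequences freely. A $Z$-sequence satisfies $\Vert \nabla u \Vert = O(k)$ and $\Vert (\Delta + k^2) u \Vert = o(k)$.

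\begin{lem}\label{lem_reduction}
Assume that $Z \neq \partial \Omega$ and that there is no $Z$-sequence. Then observability for $(\Gamma, T)$ holds for some $T > 0$ and some open set $\Gamma$ with $\dist(Z, \Gamma) > 0$.
\end{lem}

We also record a standard consequence of observability for $(\Gamma, T)$:
\begin{equation}\label{eq_resolvent}
k \Vert v \Vert \lesssim \Vert (\Delta + k^2) v \Vert + \Vert \partial_\nu v \Vert_{L^2(\Gamma)}, \quad k > 0, \quad v \in H^2(\Omega) \cap H_0^1(\Omega).
\end{equation}
Indeed, $e^{ikt} v$ is the sum of the solution of (\ref{eq_wave}) with data $(v, ikv)$ and of a Duhamel term, whose Neumann trace is $O(\Vert (\Delta + k^2) v \Vert)$ in $L^2((0, T) \times \partial \Omega)$ by \cite{LLT}.

\subsection{Localization of unobserved wave packets}

For $v \in H^2(\Omega) \cap H_0^1(\Omega)$ and a smooth real vector field $Y$, the Rellich identity reads
\begin{equation}\label{eq_rellich}
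\begin{split}
\int_{\partial \Omega} (Y \cdot \nu) \vert \partial_\nu v \vert^2 = \ & 2 \Re \left\langle (\Delta + k^2) v, Y \cdot \nabla v \right\rangle + 2 \Re \sum_{i, l} \int_\Omega \partial_i Y_l \, \partial_i v \, \partial_l \overline{v} \\
& - \int_\Omega (\Div Y) \left( \vert \nabla v \vert^2 - k^2 \vert v \vert^2 \right).
\end{split}
\end{equation}
The next lemma is a simple case of the propagation results of \cite{GL} and \cite{BDL1}. A direct proof is given in Appendix B.

\begin{lem}\label{lem_measure}
Let $u$ be a $Z$-sequence. After extraction, there exists a probability measure $\mu$ on $\overline{\Omega} \times \mathbb{S}^{d-1}$ such that, for $a \in \mathscr{C}^\infty(\overline{\Omega})$ and $1 \leq l \leq d$,
\[\int_\Omega a \vert u \vert^2 \longrightarrow \int a(X) \, \mathrm{d}\mu(X, \xi), \qquad k^{-2} \int_\Omega a \vert \partial_l u \vert^2 \longrightarrow \int a(X) \xi_l^2 \, \mathrm{d}\mu(X, \xi).\]
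If $(X, \xi) \in \supp \mu$ and $X \notin Z$, then $X$ lies on a $Z$-chord parallel to $\xi$.
\end{lem}

\section{Construction of the domain}

In Sections 2 and 3, $d = 2$ and points are written $X = (x, y)$. Each half of the domain depends on a parameter $\sigma \in \{0, 1\}$, which is displayed only when needed. For $j \geq 1$, set
\[\theta_j = 100^{-j}, \quad x_j = - \frac1j, \quad \tau_j = x_{j+1} - x_j, \quad K_j = e^{\sqrt{j}}, \quad \epsilon_j = e^{-10 \sqrt{j + \sigma/2}}, \quad w_j = \epsilon_j \tau_j.\]
Note that $\tau_j \asymp j^{-2}$ and $\epsilon_j \asymp K_j^{-10}$, and that $\theta_j$ decays faster than any power of $w_j$. We choose successively a large integer $j_0$, a small number $\delta$, and large integers $j_1$ and $n_1$, the same for both values of $\sigma$. Implied constants are absolute in Sections 2.1 and 2.2. Afterwards they may depend on the choices already made, but never on the indices $j$, $n$ or on the frequency $k$.

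\subsection{The floor}

We define a smooth function $\beta$ on $[-\frac12, \infty)$. Its graph over $[-\frac12, \frac12]$ is called the \emph{floor}, and the domain will lie above it.

\paragraph{The part $x < 0$.} Set $y_j = \sum_{i \geq j} \tau_i \tan \theta_i$ and $M_j = (x_j, y_j)$. The segment $[M_j, M_{j+1}]$ has inclination $- \theta_j$, and $M_j$ tends to the origin. Let $\Upsilon$ be the function whose graph is the union of these segments. Define
\begin{align*}
L_j(x) & = y_j - (x - x_j) \tan \frac{\theta_{j-1}}{4}, \\
P_j(x) & = y_j - (x - x_j) \tan \frac{\theta_{j-1} + \theta_j}{2} - \frac{\theta_j (x - x_j)^2}{2 w_j}, \\
\beta_j & = L_j + \chi\left( \frac{x - x_j}{4 w_j} \right) (P_j - L_j).
\end{align*}
Set $\beta = \beta_{j_0}$ on $[-\frac12, x_{j_0}]$, and
\[\beta = \beta_j + \eta\left( \frac{x - x_j}{\tau_j} \right) (\beta_{j+1} - \beta_j) \quad \text{on } [x_j, x_{j+1}], \quad j \geq j_0.\]
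We call \emph{mirror $j$} the parabolic arc of the floor given by
\[X_j(s) = \left( x_j + w_j s, P_j(x_j + w_j s) \right), \quad \vert s \vert \leq 4.\]
We call \emph{facet $j$} the part of the floor where $8 w_j \leq \vert x - x_j \vert \leq \tau_j / 3$. It lies in the graph of $L_j$. The mirror $j$ reflects $[M_{j-1}, M_j]$ into $[M_j, M_{j+1}]$, whereas the facet $j$ turns the inclination $- \theta_{j-1}$ into $\theta_{j-1}/2$.

Comparing each of $L_j$, $P_j$, $L_{j+1}$, $P_{j+1}$ with $\Upsilon$, one finds
\begin{equation}\label{eq_gap}
\Upsilon(x) - \beta(x) \geq \frac{\theta_j}{3} \min(x - x_j, x_{j+1} - x), \quad x \in [x_j, x_{j+1}].
\end{equation}

\begin{lem}\label{lem_clear}
There exists $c_0 > 0$ with the following property. Consider $\vert s \vert \leq c_0$ and a line whose inclination differs from $- \theta_j$ by at most $c_0 \theta_j$. If the line contains $X_j(s)$, it is strictly above the floor after this point, up to $x = x_j + \frac34 \tau_j$. If it contains $X_{j+1}(s)$, it is strictly above the floor before this point, from $x = x_j + \frac14 \tau_j$ on.
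\end{lem}

\begin{proof}
The mirror $j$ has slope less than $-40 \theta_j$, and the mirror $j + 1$ has slope greater than $-0.6 \, \theta_j$. This gives the result over the mirror concerned, whose index we call $i$. Elsewhere, one has $\vert x - x_i \vert \geq 4 w_i$, so the line differs from $\Upsilon$ by $O(c_0 \theta_j \vert x - x_i \vert)$. By (\ref{eq_gap}), $\Upsilon - \beta \geq \theta_j \vert x - x_i \vert / 9$ in the range considered.
\end{proof}

\paragraph{The part $x > 0$.} Let $N_j$ be the point with abscissa $1/j$ on the line of inclination $\theta_{j-1}/2$ through $M_j$. Its height is $(1 + o(1)) \theta_{j-1} / j$, so the inclination $\vartheta_j$ of $[N_{j+1}, N_j]$ satisfies
\[\vartheta_j = (0.99 + o(1)) \, j \, \theta_{j-1}.\]
In particular $\vartheta_{j-1} / \vartheta_j \to 100$, and we may assume that $\vartheta_{j-1} \geq 90 \vartheta_j$ for $j \geq j_0$. Let $L_j'$ be the affine function whose graph contains $N_j$ and has inclination $(\vartheta_j + \vartheta_{j-1})/2$. This line supports the convex polygon with vertices $N_i$, and it reflects $[N_{j+1}, N_j]$ into $[N_j, N_{j-1}]$. The functions $L_j'$ and $L'_{j+1}$ agree at
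\[x = \frac1j - \left( \frac{1}{101} + o(1) \right) \tau_j.\]
For $x > 0$, let $\beta$ be the convex function obtained from $\sup_{j \geq j_0} L_j'$ by rounding each such corner, by convolution with an even nonnegative mollifier of radius $\tau_j / 1000$. Then $\beta = L_j'$ for $\vert x - 1/j \vert \leq \tau_j / 200$. We call this part of the floor the \emph{side $j$}.

Set $\beta(0) = 0$. For $\frac{1}{j+1} \leq \vert x \vert \leq \frac1j$ and each $l \geq 0$, one has $\beta^{(l)}(x) = O_l(j \theta_j w_j^{-l})$, which tends to zero. Hence $\beta$ is $\mathscr{C}^\infty$ and vanishes to infinite order at $0$.

\subsection{Reflections on successive mirrors}

Set
\[\kappa_j = \frac{99 \, w_{j+1}}{400 \, \tau_j}, \qquad \lambda_j = \prod_{j_0 < i < j} \kappa_i, \qquad r_j = \frac{\lambda_j}{K_j}.\]
The number $\lambda_j$ will be the angular size of the mirror $j$ seen from the corridor. Let $\mathcal{T}_j(s)$ be the inclination of the mirror $j$ at $X_j(s)$, and let $\mathcal{A}_j(s, s')$ be that of $[X_j(s), X_{j+1}(s')]$. These functions extend holomorphically to $\vert s \vert, \vert s' \vert \leq 4$. The horizontal length of the segment is $\tau_j (1 + O(\epsilon_j))$, and a direct expansion gives
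\begin{align}
\mathcal{T}_j(s) & = - \frac{\theta_{j-1} + \theta_j}{2} - \theta_j s + O(\theta_j^3 \vert s \vert), \label{eq_T} \\
\mathcal{A}_j(s, s') & = - \theta_j + \frac{\theta_j \epsilon_j}{2} (99 s + s^2) + 2 \theta_j \kappa_j \left( s' - \frac{s'^2}{99} \right) + O(\theta_j \epsilon_j^2), \label{eq_A}
\end{align}
with $\mathcal{A}_j(0, 0) = - \theta_j$. For a polygon with vertices $X_i(s_i)$, the law of reflection on the mirror $i$ is
\begin{equation}\label{eq_reflection}
\mathcal{A}_{i-1}(s_{i-1}, s_i) + \mathcal{A}_i(s_i, s_{i+1}) = 2 \mathcal{T}_i(s_i).
\end{equation}
The mirrors are strongly dispersing, so this system can be solved by a contraction, as in the anti-integrable limit of \cite{AA}.

\begin{lem}\label{lem_chain}
Let $j_0$ be large enough. Consider $j_0 + 2 \leq j \leq \infty$ and complex numbers $\vert a \vert, \vert s \vert < 3$. The equations (\ref{eq_reflection}), for $j_0 < i < j$, have a unique solution with $\vert s_i \vert \leq 3$, $s_{j_0} = a$ and, if $j < \infty$, $s_j = s$. It is holomorphic in the data, real for real data, and zero for zero data. For $j_0 < i < j$, one has
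\begin{equation}\label{eq_chain_1}
\vert s_i \vert \leq C \epsilon_i, \qquad \vert \partial_a s_i \vert \leq \prod_{j_0 < l \leq i} (C \epsilon_l).
\end{equation}
If $j < \infty$, one also has
\begin{equation}\label{eq_chain_2}
\left\vert (-1)^{j - j_0 - 1} \lambda_j^{-1} \partial_s s_{j_0 + 1} - 1 \right\vert \leq \frac12.
\end{equation}
\end{lem}

\begin{proof}
Equation (\ref{eq_reflection}) reads $s_i = F_i(s_{i-1}, s_i, s_{i+1})$, where
\[F_i = s_i - \frac{\mathcal{A}_{i-1} + \mathcal{A}_i - 2 \mathcal{T}_i}{2 \theta_i}.\]
One has $F_i(0) = 0$. By (\ref{eq_T}), (\ref{eq_A}) and the Cauchy estimates, on the polydisc of radius $3$,
\[\vert F_i \vert + \vert \nabla F_i \vert \lesssim \epsilon_i, \qquad \partial_3 F_i = - \kappa_i \left( 1 - \frac{2 s_{i+1}}{99} + O(\epsilon_i) \right).\]
For large $j_0$, the map $(F_i)_i$ is a contraction of the ball of radius $3$ of $\ell^\infty$. Its fixed point is a uniform limit of holomorphic iterates, and it satisfies the first bound of (\ref{eq_chain_1}). Differentiating the equations gives
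\[\sup_{l \geq i} \vert \partial_a s_l \vert \leq C \epsilon_i \sup_{l \geq i - 1} \vert \partial_a s_l \vert,\]
and the second bound follows, as $\partial_a s_{j_0} = 1$. Since $\partial_s s_{j_0} = 0$, an induction gives $\partial_s s_i = \rho_i \, \partial_s s_{i+1}$, with $\rho_{j_0} = 0$ and
\[\rho_i = \frac{\partial_3 F_i}{1 - \partial_2 F_i - \rho_{i-1} \partial_1 F_i} = - \kappa_i \left( 1 - \frac{2 s_{i+1}}{99} + O(\epsilon_i) \right).\]
Here $s_{i+1} = O(\epsilon_i)$, except for $i = j - 1$, where $\vert s_{i+1} \vert < 3$. As $\sum_{i \geq j_0} \epsilon_i$ is small, the product of these relations gives (\ref{eq_chain_2}).
\end{proof}

We write $s_i^*(a)$ for the solution with $j = \infty$.

\subsection{The domain and the periodic ray}

We fix $j_0 \geq 1000$ so large that all of the above holds, that the inclinations met so far are less than $10^{-3}$, and that $C \epsilon_{j_0} \leq c_0$ for the absolute constants $C$ in (\ref{eq_A}) and (\ref{eq_chain_1}). From now on, the product in (\ref{eq_chain_1}) is $O(K_i^{-30})$.

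Let $A = (x_A, y_A)$ be the point at distance $1$ to the left of $M_{j_0}$, on the line of inclination $- \theta_{j_0 - 1}$ through $M_{j_0}$. Let $E$ be the point of the graph of $L'_{j_0}$ at distance $1$ to the right of $N_{j_0}$. These two points do not depend on $\sigma$.

\paragraph{The collimator.} For small real $a$, consider the line through $X_{j_0}(a)$ with inclination
\[2 \mathcal{T}_{j_0}(a) - \mathcal{A}_{j_0}\left( a, s^*_{j_0+1}(a) \right).\]
A ray arriving from the left along this line is reflected by all the mirrors, at the points $X_i(s_i^*(a))$. When $a$ increases from $0$, the inclination decreases, with derivative close to $-2 \theta_{j_0}$, and $X_{j_0}(a)$ moves transversally to the upper side of the line $(A M_{j_0})$. The focal point of this family of lines therefore lies beyond $M_{j_0}$, at a distance $\varrho > 1$ from $A$. In particular the lines foliate a neighbourhood of $A$, where their unit direction is the gradient of an analytic function $\phi^*$.

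We call \emph{collimator} a short arc of the level curve of $\phi^* + y$ through $A$. Its normal is $\nabla \phi^* - (0, -1)$, so it reflects the downward vertical rays exactly into the lines of the family.

\paragraph{The two halves.} We join the floor, the collimator and a segment through $E$ by smooth arcs, so as to bound an L-shaped Jordan domain $\Omega_\sigma$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The part of $\Omega_\sigma$ in $\{y > \frac14\}$ is the rectangle $\{\vert x - x_A \vert < \frac{1}{10}, \ \frac14 < y < y_A + \frac12\}$. The boundary is smooth, except at the two top corners.
\item The boundary contains the floor, the collimator, and a segment centred at $E$ and perpendicular to the graph of $L'_{j_0}$.
\item The set $\Omega_\sigma$ contains the open vertical segment from $A$ to the top side, the open segment $(A, M_{j_0})$, the part of the graph of $L'_{j_0}$ strictly between $x = \frac12$ and $E$, and the region $\{- \frac12 \leq x \leq 0.95, \ \beta(x) < y < \frac15\}$.
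\end{enumerate}
Let $S$ be the open top side, which is common to $\Omega_0$ and $\Omega_1$. We define $\Omega$ as the union of $\Omega_0$, of $S$, and of the mirror image of $\Omega_1$ in $S$. It is a bounded, simply connected domain with $\mathscr{C}^\infty$ boundary. We identify $\Omega_1$ with its image, and describe each half in its own coordinates. The two rectangles form the \emph{corridor}, whose \emph{axis} is the segment joining the two points $A$.

\paragraph{The ray $\gamma$.} Start from the midpoint of $S$ and go down to $A$ in $\Omega_0$. Follow the polygon $A, M_{j_0}, M_{j_0+1}, \dots$ to the origin, then the graph of $\beta$ to $E$. At $E$ the incidence is normal, so return along the same path. After crossing $S$, do the same in $\Omega_1$, and repeat periodically. This defines a unit speed curve $\gamma$.

The reflections at $A$, $M_j$ and $E$ are transversal and isolated. For $0 < x \leq \frac12$, the curve glides along a convex arc of the boundary, and it leaves this arc in a straight line at a point of zero curvature. If $\gamma(t_0)$ is the origin, where the curvature also vanishes, then the velocity at time $t$ differs from a constant horizontal vector by $O(\vert t - t_0 \vert^l)$ for every $l$. Its derivative at $t_0$ is zero. Hence $\gamma$ is a periodic generalized ray. It meets $\partial \Omega$ along the compact set $Z = Z_0 \cup Z_1$, where
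\[Z_\sigma = \{A, E\} \cup \{M_j, \ j \geq j_0\} \cup \left\{ (x, \beta(x)), \ 0 \leq x \leq \tfrac12 \right\}.\]

Write $\vartheta = \vartheta_{j_0 - 1}$, let $y_*$ be the height of $N_{j_0}$, and set
\[B_\sigma = \left\{ (x, y) \in \overline{\Omega_\sigma}, \ x \geq 0, \ y \geq y_* + 0.6 \, \vartheta \right\}.\]

\begin{lem}\label{lem_chords}
The sets $B_0$ and $B_1$ meet neither $Z$ nor any $Z$-chord. The only $Z$-chord which meets the closed corridor is the axis.
\end{lem}

\begin{proof}
The points of $Z_\sigma$ have heights between $0$ and $y_* + 0.51 \vartheta$. For $E$ this follows from $\vartheta_{j_0} \leq \vartheta / 90$, and for $A$ from $y_A \leq 2 \theta_{j_0 - 1}$. A chord with both endpoints in $Z_\sigma$ thus lies below $B_\sigma$ and below the corridor. A chord joining $Z_0$ to $Z_1$ goes through the whole corridor, which has width $\frac15$ and length at least $\frac12$. Its endpoints therefore satisfy $\vert x - x_A \vert \leq \frac15$, so they are the two points $A$.
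\end{proof}

\subsection{Rays issued from the corridor}

Set $Q(q) = (x_A + q, y_A + \frac12) \in S$. We call \emph{ray $(q, p)$} the billiard trajectory in $\Omega_\sigma$ which starts from $Q(q)$ in the direction $(p, - \Lambda(p))$. For fixed $q$, these rays form a fan. A fan is \emph{diverging} where the curvature of its wave fronts, counted positively for a point source, is finite and positive.

\begin{lem}\label{lem_beam}
There exist $\delta \in (0, \frac{1}{20})$ and $j_1$, with $r_{j_1} \leq \frac{1}{20}$, such that for $j \geq j_1$ there are holomorphic functions $p_j$, $\alpha_j$ on $\{\vert q \vert < 2 \delta, \ \vert s \vert < 2\}$, real for real arguments, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item One has $p_j = \lambda_j m_j \cdot (s - e_j)$, where $m_j$ and $e_j$ are holomorphic, $\vert m_j \vert \asymp 1$ and $e_j = O(K_j^{-30})$. Moreover,
\[\alpha_j = - \theta_j \left( 1 + 2 s + O(\epsilon_j \vert s \vert + K_j^{-30}) \right), \qquad \partial_q \alpha_j = O(\theta_j K_j^{-30}).\]
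\item For real $\vert q \vert \leq \delta$, the function $p_j(q, \cdot)$ maps an interval, on which $s = O(K_j^{-1})$, onto $[-3 r_j, 3 r_j]$. On this interval, $\vert \partial_s p_j \vert \asymp \lambda_j$ and $- \partial_s \alpha_j \asymp \theta_j$. The ray $(q, p_j(q, s))$ is reflected transversally by the collimator and by the mirrors $j_0, \dots, j$. It leaves $X_j(s)$ with inclination $\alpha_j(q, s)$, and has no other contact with the boundary up to $x = x_j + \frac34 \tau_j$.
\item For $\vert q \vert \leq \delta$, the fan $\vert p \vert \leq 3 r_{j_1}$ is diverging from $Q(q)$ up to the mirror $j_1$. The length of its rays up to the mirror $j_0$ differs from $\frac32$ by at most $\frac{1}{200}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $(q, p)$ near $0$, let $a$ and $s_{j_0+1}$ be the parameters of the reflections of the ray $(q, p)$ on the first two mirrors, and set $h = s_{j_0+1} - s^*_{j_0+1}(a)$. As the reflections are transversal, $(q, p) \mapsto (a, h)$ is an analytic local diffeomorphism. By the definition of the collimator, it maps $\{p = 0\}$ to $\{h = 0\}$. Its inverse therefore has the form
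\[q = \mathcal{Q}(a, h), \quad p = h \, \mathcal{M}(a, h), \qquad \partial_a \mathcal{Q}(0, 0) \neq 0, \quad \mathcal{M}(0, 0) \neq 0.\]
Let $h_j(a, s)$ be the value of $h$ for the solution of Lemma \ref{lem_chain}. By uniqueness, it vanishes for $s = s_j^*(a)$. Hence (\ref{eq_chain_2}) gives
\[h_j(a, s) = \lambda_j \tilde{m}_j(a, s) \left( s - s_j^*(a) \right), \qquad \tfrac12 \leq \vert \tilde{m}_j \vert \leq \tfrac32.\]
In particular $h_j$ tends to zero uniformly. For $\delta$ small and $j$ large, the equation $q = \mathcal{Q}(a, h_j(a, s))$ thus has a holomorphic solution $a = a_j(q, s) = O(\delta + \lambda_j)$, with $\partial_q a_j = O(1)$. With this value of $a$, set
\[p_j = h_j \, \mathcal{M}(a, h_j), \qquad e_j = s_j^*(a), \qquad \alpha_j = 2 \mathcal{T}_j(s) - \mathcal{A}_{j-1}(s_{j-1}, s).\]
By (\ref{eq_chain_1}), $e_j$ and $\partial_q s_{j-1}$ are $O(K_j^{-30})$, and $\vert s_{j-1} \vert \lesssim \vert s \vert + K_j^{-30}$. Since $\nabla \mathcal{A}_{j-1} = O(\theta_j \epsilon_j)$, this proves \emph{(i)}.

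The statements on $p_j$ and $\partial_s \alpha_j$ in \emph{(ii)} follow from \emph{(i)} and the Cauchy estimates, for large $j_1$. All the $s_i$ are then at most $c_0$ in absolute value, so Lemma \ref{lem_clear} shows that the polygon meets the boundary only at its vertices.

For \emph{(iii)}, recall the mirror equation (see Chapter 3 of \cite{CM}). At a reflection, the curvature of a wave front is increased by a number which depends only on the ray, and which is positive on a dispersing arc. Along the ray $(0, 0)$, this number is $- 1 / \varrho$ at $A$, since the collimator focuses a parallel beam at distance $\varrho$. The fan issued from $Q(0)$ reaches $A$ with curvature $2$, and leaves it with curvature $2 - 1/\varrho > 0$. By continuity, the curvature after the collimator is positive for all small $(q, p)$. It stays positive during free flights and at the mirrors, because $P_j'' < 0$. The statement on the length also follows by continuity.
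\end{proof}

\begin{lem}[Escape]\label{lem_escape}
There exists $n_1 > j_1$ such that the following holds for $n \geq n_1$, $\vert q \vert \leq \delta$ and
\[K_n \lambda_n \leq \vert p \vert \leq 2 r_{n-1}.\]
After the mirror $n - 1$, the ray $(q, p)$ is reflected transversally by the facet $n$, then by the sides $n, n-1, \dots, j_0$. It has no other contact with the boundary up to the length $2.3$, and its points at lengths between $2.25$ and $2.3$ belong to $B_\sigma$.
\end{lem}

\begin{proof}
The ray leaves the mirror $n - 1$ at a point $X_{n-1}(s)$. As $\lambda_n \asymp \epsilon_n \lambda_{n-1}$, Lemma \ref{lem_beam} gives
\[K_n \epsilon_n \lesssim \vert s \vert \lesssim K_n^{-1}, \qquad \alpha_{n-1} = - \theta_{n-1} \left( 1 + (2 + o(1)) s \right).\]
The point $X_{n-1}(s)$ is at vertical distance $O(\theta_n w_n \vert s \vert)$ from the line $(M_{n-1} M_n)$. The line carrying the ray therefore passes at a vertical distance $\asymp \theta_n \tau_n \vert s \vert$ from $M_n$. It meets the graph of $L_n$ at an abscissa $x'$ such that
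\[K_n w_n \lesssim \vert x' - x_n \vert \lesssim \tau_n / K_n,\]
hence on the facet $n$. The broken line reflected at this point is at a height $\asymp \theta_n \vert x - x' \vert$ above $L_n$. For $\vert x - x_n \vert \leq \tau_n / 3$, the function $\beta - L_n$ is $O(\theta_n w_n)$, and it vanishes unless $\vert x - x_n \vert \leq 8 w_n$. So the broken line touches the floor only at $x'$ in this range. To the left of this range, there is no contact by Lemma \ref{lem_beam}. To the right, up to $x = 0$, the ray is higher than $M_n$ while the floor is lower.

The reflected ray has inclination $\theta_{n-1}/2 + O(\theta_n / K_n)$, which belongs to $(0, \vartheta_n)$. It passes at a distance $O(\theta_n / K_n)$ from $N_n$. It thus meets the graph of $L_n'$ at a distance $O(K_n^{-1}) = o(\tau_n)$ from $N_n$, that is, on the side $n$.

Assume that the ray has been reflected by the sides $n, \dots, i + 1$, for some $i \geq j_0$. These sides are straight, and they also reflect the polygon $N_{n+1}, N_n, \dots, N_i$. By unfolding, the ray now makes an angle at most $\vartheta_n$ with $[N_{i+1}, N_i]$, and it passes at a distance at most $2 (n - i) \tau_i \vartheta_n$ from $N_i$. Its angle with the side $i$ is at least $(\vartheta_{i-1} - \vartheta_i)/2 - \vartheta_n \geq 43 \vartheta_i$. It therefore meets the graph of $L_i'$ at a distance from $N_i$ at most
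\[\frac{2 (n - i) \tau_i \vartheta_n}{40 \vartheta_i} \leq \frac{(n - i) \, 90^{-(n - i)}}{20} \tau_i \leq \frac{\tau_i}{1800},\]
that is, on the side $i$. This completes the induction. There is no other contact, since $\beta$ is convex for $x \geq 0$.

As $n \to \infty$, the last segment tends uniformly to the half-line of inclination $\vartheta$ issued from $N_{j_0}$. The length of the ray up to the side $j_0$ lies in $[1.49, 1.51]$. At a length in $[2.25, 2.3]$, the ray has thus travelled between $0.74$ and $0.81$ on its last segment. It is still in the region described in (c), and its height exceeds $y_* + 0.7 \vartheta$.
\end{proof}

For $n \geq n_1$, set
\[I_{n, \sigma} = \left\{ \xi \in \R, \ K_n^2 \lambda_{n, \sigma} \leq \vert \xi \vert \leq K_n^{-2} \lambda_{n-1, \sigma} \right\}.\]
For fixed $\sigma$, these sets are pairwise disjoint. The next lemma is the reason for using two different halves.

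\begin{lem}[Interlacing]\label{lem_interlacing}
If $n_1$ is large enough, then for $n_1 \leq n_2 \leq n_3$,
\[\bigcup_{n = n_2}^{n_3} \left( I_{n, 0} \cup I_{n, 1} \right) \supset \left\{ K_{n_3}^2 \lambda_{n_3, 0} \leq \vert \xi \vert \leq K_{n_2}^{-2} \lambda_{n_2 - 1, 0} \right\}.\]
\end{lem}

\begin{proof}
One has
\[\log \frac{\lambda_{n, 1}}{\lambda_{n, 0}} = - 10 \sum_{i = j_0 + 2}^{n} \left( \sqrt{i + 1/2} - \sqrt{i} \right) = - 5 \sqrt{n} + O(1).\]
Hence $\lambda_{n, 1} \asymp K_n^{-5} \lambda_{n, 0}$ and $\lambda_{n-1, 1} \asymp K_n^5 \lambda_{n, 0}$. The bounds defining $I_{n, 1}$ are thus of order $K_n^{-3} \lambda_{n, 0}$ and $K_n^3 \lambda_{n, 0}$. For large $n$, this set contains the gap $K_{n+1}^{-2} \lambda_{n, 0} \leq \vert \xi \vert \leq K_n^2 \lambda_{n, 0}$ between $I_{n+1, 0}$ and $I_{n, 0}$.
\end{proof}

\begin{rem}
By Lemmas \ref{lem_escape} and \ref{lem_interlacing}, a trajectory which crosses $S$ with $\vert q \vert \leq \delta$ and $p \neq 0$ small reaches $B_0$ or $B_1$ within the length $2.3$, in one of the two directions of time. If $p = 0$, it has infinitely many reflections in finite time. Hence $\gamma$ is not a locally uniform limit of broken rays.
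\end{rem}

\section{Propagation of waves along the escaping rays}

\subsection{The main estimate and the construction of an approximate solution}

Fix $\sigma$, and fix $\psi \in \mathscr{C}^\infty_\mathrm{c}((0.05, 0.1), \R)$ with $\int \psi = 1$. For $g \in L^2(\R)$ and $k \geq 1$, define a superposition of point sources by
\begin{equation}\label{eq_def_W}
\mathcal{W} g (X) = k^{\frac12} \int e^{i k \phi} \left( \frac{\Lambda(p)}{\phi} \right)^{\frac12} \chi\left( \frac{p}{r_{j_1}} \right) \psi(\phi) \, \chi\left( \frac{2q}{\delta} \right) g(q) \, \mathrm{d}q, \quad X \in \Omega_\sigma,
\end{equation}
where $p$ and $\phi$ are given by $X = Q(q) + \phi \, (p, - \Lambda(p))$. This function is supported in the corridor, and we extend it by zero to $\Omega$. Set $t_1 = 2.2$, and consider the unitary operator
\[\mathcal{U} = \exp\left( i t_1 \frac{\Delta + k^2}{2k} \right)\]
on $L^2(\Omega)$, with the Dirichlet condition.

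\begin{thm}[Escape of waves]\label{thm_escape}
There exists $C > 0$ such that for $k \geq 1$, $n \geq n_1$, and $g \in L^2(\R)$ with $\supp \hat{g} \subset I_{n, \sigma}$, one has
\[\Vert \mathcal{U} \mathcal{W} g \Vert_{L^2(\Omega \setminus B_\sigma)} \leq C \left( n^2 K_n^{-\frac12} + k^{-\frac12} e^{Cn} \right) \Vert g \Vert.\]
\end{thm}

No relation between $\lambda_n$ and the wavelength $1/k$ is assumed. This is essential, because a wave can concentrate on angles of order $1/k$.

\begin{proof}
Fix $\vert q \vert \leq \delta$. Write $X = X(q, p, \phi)$ for the point of the ray $(q, p)$ at length $\phi$, write $\omega$ for its direction, and set $J = \vert \partial_p X \vert$. We call \emph{leg} the part of the fan between two consecutive reflections, before the first one, or after the last one. The \emph{leg $j$} is the one which starts on the mirror $j$. The first variation of the length gives
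\[\omega \cdot \mathrm{d}X = \mathrm{d}\phi + p \, \mathrm{d}q\]
on every leg, and $J$ is continuous at reflections. Where $J \neq 0$, one can regard $p$ and $\phi$ as functions of $(X, q)$, and then
\begin{equation}\label{eq_optics}
\nabla \phi = \omega, \qquad \partial_q \phi = - p, \qquad \mathrm{d}x \, \mathrm{d}y = J \, \mathrm{d}p \, \mathrm{d}\phi, \qquad \Delta \phi = \frac{\partial_\phi J}{J}.
\end{equation}
On the first leg, $J = \phi / \Lambda(p)$.

\paragraph{Coordinates on the legs.} For $j \geq j_1$, let $\ell$ be the length travelled since the mirror $j$. By Lemma \ref{lem_beam}, the leg $j$ is given, for $\vert p \vert \leq 3 r_j$, by
\begin{equation}\label{eq_leg}
X = X_j(s) + \ell \omega, \qquad \omega = (\cos \alpha_j, \sin \alpha_j), \qquad p = p_j(q, s).
\end{equation}
Set $\omega^\perp = (- \sin \alpha_j, \cos \alpha_j)$. The numbers $X_j' \cdot \omega^\perp$ and $\partial_s \alpha_j$ are both negative, of order $\theta_j w_j$ and $\theta_j$. Hence the Jacobian $\mathcal{J}$ of $(s, \ell) \mapsto X$ satisfies
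\begin{equation}\label{eq_jacobian}
\mathcal{J} = \left\vert X_j' \cdot \omega^\perp + \ell \, \partial_s \alpha_j \right\vert \asymp \theta_j (w_j + \ell), \qquad J = \frac{\mathcal{J}}{\vert \partial_s p_j \vert}.
\end{equation}
This map is one-to-one for $\ell \geq 0$: if $s' > s$, the ray with parameter $s'$ starts below the line carrying the ray with parameter $s$, and has a smaller inclination. By Lemma \ref{lem_beam}-\emph{(iii)}, the finitely many legs before the mirror $j_1$ are diverging fans of small aperture, so $(p, \phi)$ are coordinates on them for the same reason. For the rays of Lemma \ref{lem_escape}, all the reflections after the mirror $n - 1$ take place on straight lines. Each later leg is thus the image under an isometry of a part of (\ref{eq_leg}), with $j = n - 1$ and $\ell \leq 3$.

\paragraph{The cut-off.} We narrow the fan in the middle third of each leg, so that it fits on the next mirror. On the leg $n - 1$, we remove instead the rays which come close to the mirror $n$. Set
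\[\chi_j(p) = \chi\left( \frac{p}{r_j} \right) - \chi\left( \frac{p}{r_{j+1}} \right) \quad \text{for } j_1 \leq j \leq n - 2, \qquad \chi_{n-1}(p) = \chi\left( \frac{p}{K_n \lambda_n} \right),\]
and define
\[\zeta = \left\{
\begin{array}{ll}
\chi(p / r_{j_1}) & \text{before the mirror } j_1, \\
\chi(p / r_j) - \eta(\ell / \tau_j) \chi_j(p) & \text{on the leg } j, \quad j_1 \leq j \leq n - 1, \\
\chi(p / r_{n-1}) - \chi_{n-1}(p) & \text{after the leg } n - 1.
\end{array}
\right.\]
We may assume that $2 K_n \lambda_n \leq r_{n-1}$. The last expression is then supported in the range of Lemma \ref{lem_escape}. The function $\zeta$ is constant along each ray near each reflection.

\paragraph{The approximate solution.} For $t \in [0, t_1]$, set $b = J^{-1/2} \zeta \, \psi(\phi - t)$ on each leg, and
\[W(t, X) = k^{\frac12} \int \sum_{\text{legs}} \pm \, e^{i k \phi} \, b \ \chi\left( \frac{2q}{\delta} \right) g(q) \, \mathrm{d}q.\]
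Each term is extended by zero outside its leg. The sign is $+$ on the first leg and changes at each reflection. By Lemmas \ref{lem_beam} and \ref{lem_escape}, the support of each term meets $\partial \Omega$ only at the ends of its leg, where the rays are transversal. Each term is therefore smooth on $\overline{\Omega}$. At a reflection point, the incoming and outgoing terms have the same $\phi$, $J$ and $\zeta$, and opposite signs. Hence $W$ vanishes on $\partial \Omega$. One has $W(0) = \mathcal{W} g$, and $W(t_1)$ is supported in $B_\sigma$ by Lemma \ref{lem_escape}.

Set $\mathcal{L} = i \partial_t + (2k)^{-1} (\Delta + k^2)$. By (\ref{eq_optics}),
\begin{align*}
\mathcal{L} \left( e^{ik\phi} b \right) & = e^{ik\phi} \left( i \left( \partial_t + \partial_\phi + \frac{\partial_\phi J}{2 J} \right) b + \frac{\Delta b}{2k} \right) \\
& = e^{ik\phi} \left( i J^{-\frac12} (\partial_\phi \zeta) \, \psi(\phi - t) + \frac{\Delta b}{2k} \right).
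\end{align*}
Thus $\mathcal{L} W = R - i \sum_{j = j_1}^{n-1} R_j$, where $R$ collects the terms containing $\Delta b$, and where, in the coordinates of the leg $j$,
\[R_j = k^{\frac12} \int e^{ik\phi} \, b_j \, g(q) \, \mathrm{d}q, \qquad b_j = \tau_j^{-1} J^{-\frac12} \, \eta'\left( \frac{\ell}{\tau_j} \right) \chi_j(p) \, \psi(\phi - t) \, \chi\left( \frac{2q}{\delta} \right).\]

\begin{lem}\label{lem_errors}
Uniformly for $t \in [0, t_1]$, one has
\[\Vert R \Vert \lesssim k^{-\frac12} e^{Cn} \Vert g \Vert \qquad \text{and} \qquad \Vert R_j \Vert \lesssim \tau_j^{-\frac12} K_n^{-\frac12} \Vert g \Vert.\]
\end{lem}

This lemma is proved in Section 3.2. The Duhamel formula gives
\[\Vert \mathcal{U} \mathcal{W} g - W(t_1) \Vert \leq \int_0^{t_1} \Vert \mathcal{L} W(t) \Vert \, \mathrm{d}t.\]
Since $\sum_{j < n} \tau_j^{-1/2} \lesssim n^2$, Theorem \ref{thm_escape} follows.
\end{proof}

\subsection{Analysis of the error terms}

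We prove Lemma \ref{lem_errors}. By Lemma \ref{lem_beam} and the Cauchy estimates, each derivative in $(q, s)$ of $p_j / \lambda_j$, $\alpha_j / \theta_j$ and $X_j' \cdot \omega^\perp / (\theta_j w_j)$ is bounded for $\vert q \vert \leq \delta$ and $\vert s \vert \leq 1$, uniformly in $j$.

\subsubsection{The error of geometrical optics}

Consider the leg $j$, with $j_1 \leq j \leq n - 1$, continued up to $\ell = 3$. The map $(s, \ell) \mapsto X$ has bounded derivatives, and its Jacobian is at least $e^{-Cj}$ by (\ref{eq_jacobian}). The first and second derivatives of its inverse are thus $O(e^{Cj})$.

The derivatives of $b$ in $(s, \ell)$ of order at most two are also $O(e^{Cj})$. For $J^{-1/2}$, this follows from (\ref{eq_jacobian}). For $\psi(\phi - t)$, it follows from $\partial_\ell \phi = 1$ and $\partial_s \phi = \omega \cdot X_j'$. The function $\zeta$ involves only $\ell / \tau_j$ and quotients $p / r$, with $r \geq r_{j+1} \asymp K_j^{-11} \lambda_j$.

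Hence $\vert \Delta b \vert \lesssim e^{Cn}$ on these legs, and on the later ones by isometry. On the legs before the mirror $j_1$, $b$ is a fixed smooth function. There are $O(n)$ legs, and $\int_{\vert q \vert \leq \delta} \vert g \vert \lesssim \Vert g \Vert$. This gives the bound for $R$.

\subsubsection{The error due to the cut-off}

Fix $j \in \{j_1, \dots, n - 1\}$. On the support of $b_j$, one has $\tau_j / 3 \leq \ell \leq 2 \tau_j / 3$ and $\vert p \vert \leq 2 r_j$. In particular $b_j$, extended by zero, is a smooth function of $(X, q)$. We write a dot for the derivative in $q$ at fixed $X$. Differentiating (\ref{eq_leg}), and projecting on $\omega^\perp$ and on $\omega$, one finds
\[\dot{s} = - \frac{\ell \, \partial_q \alpha_j}{X_j' \cdot \omega^\perp + \ell \, \partial_s \alpha_j} = O(K_j^{-30}), \qquad \dot{\ell} = - (X_j' \cdot \omega) \, \dot{s} = O(w_j).\]
Since $p = \lambda_j m_j \cdot (s - e_j)$, and since the derivatives of $e_j$ are $O(K_j^{-30})$, this gives
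\begin{equation}\label{eq_p_dot}
\vert \dot{p} \vert \lesssim \vert p \vert + \lambda_j K_j^{-30} \lesssim \vert p \vert + r_{j+1}.
\end{equation}
By (\ref{eq_jacobian}), it also gives $\vert \dot{J} \vert \lesssim J$. Together with $\dot{\phi} = - p$, these bounds imply
\begin{equation}\label{eq_b_dot}
\vert b_j \vert + \vert \dot{b}_j \vert \lesssim \tau_j^{-1} J^{-\frac12}.
\end{equation}

Next, we claim that
\begin{equation}\label{eq_separation}
\vert \dot{p} \vert \lesssim \vert \xi - p \vert \quad \text{on } \supp b_j \text{ for } \xi \in I_{n, \sigma}, \qquad \int_{I_{n, \sigma}} \int_{\supp \chi_j} \frac{\mathrm{d}p \, \mathrm{d}\xi}{\vert \xi - p \vert^2} \lesssim K_n^{-1}.
\end{equation}
If $j \leq n - 2$, then $\vert p \vert \geq r_{j+1} \geq r_{n-1}$ on $\supp \chi_j$, while $\vert \xi \vert \leq r_{n-1} / K_n$. Hence $\vert \xi - p \vert \geq \vert p \vert / 2$. If $j = n - 1$, then $\vert p \vert \leq 2 K_n \lambda_n$ and $r_n \leq K_n \lambda_n$, while $\vert \xi \vert \geq K_n^2 \lambda_n$. Hence $\vert \xi - p \vert \geq \vert \xi \vert / 2$. In both cases, (\ref{eq_separation}) follows from these inequalities and from (\ref{eq_p_dot}).

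By Fourier inversion,
\[R_j(X) = \int_{I_{n, \sigma}} H(X, \xi) \hat{g}(\xi) \, \mathrm{d}\xi, \qquad H(X, \xi) = \frac{k}{\sqrt{2\pi}} \int e^{i k (\phi + q \xi)} b_j \, \mathrm{d}q.\]
The derivative in $q$ of $\phi + q \xi$ is $\xi - p$. One integration by parts removes the factor $k$, and (\ref{eq_b_dot}) and (\ref{eq_separation}) give
\[\vert H(X, \xi) \vert \lesssim \tau_j^{-1} \int_{\vert q \vert \leq \delta} \frac{J^{-1/2} \, \mathbf{1}_{\supp b_j}(X, q)}{\vert \xi - p \vert} \, \mathrm{d}q.\]
We take the norm of $L^2(\Omega \times I_{n, \sigma})$ under the integral sign. For fixed $q$, the area element is $J \, \mathrm{d}p \, \mathrm{d}\ell$, and $\ell$ ranges over an interval of length $\tau_j / 3$. Thus (\ref{eq_separation}) yields
\[\Vert H \Vert_{L^2(\Omega \times I_{n, \sigma})} \lesssim \tau_j^{-\frac12} K_n^{-\frac12}.\]
This is a Hilbert-Schmidt bound for the operator $\hat{g} \mapsto R_j$, and Lemma \ref{lem_errors} is proved.

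\section{Observability without geometric control}

\subsection{The planar case}

We prove Theorem \ref{thm_main} for $d = 2$, with the domain and the ray of Section 2.3. Since $\gamma(\R)$ is compact and meets $\partial \Omega$ along $Z$, it suffices by Lemma \ref{lem_reduction} to show that there is no $Z$-sequence. Assume that $u$ is one.

In the corridor, use the coordinates $q = x - x_A$ and $z = y_A + \frac12 - y$ of $\Omega_0$, so that $\Omega_0$ lies in $\{z > 0\}$ and $\Omega_1$ in $\{z < 0\}$. Set $\mathcal{R} = \{\vert q \vert \leq \frac{1}{10}, \ \vert z \vert \leq \frac15\}$. By Lemmas \ref{lem_measure} and \ref{lem_chords},
\begin{equation}\label{eq_concentration}
\Vert u \Vert_{L^2(B_0 \cup B_1)} \longrightarrow 0, \qquad k^{-1} \Vert \partial_q u \Vert_{L^2(\mathcal{R})} \longrightarrow 0,
\end{equation}
and $u$ and $k^{-1} \nabla u$ tend to zero in $L^2(\mathcal{R} \cap \{\vert q \vert \geq \delta / 8\})$.

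\paragraph{Step 1: Decomposition in the corridor.} Set $v = \chi(8 q / \delta) u$ on the strip $\vert z \vert \leq \frac15$. In $L^2$, one has $u - v = o(1)$ on $\mathcal{R}$, and $(\Delta + k^2) v = o(k)$. Let $\hat{v}(\xi, z)$ be the Fourier transform of $v$ in $q$. Then
\[\partial_z^2 \hat{v} + k^2 (1 - \xi^2) \hat{v} = o(k), \qquad \xi \hat{v} = o(1).\]
Define $g_\pm \in L^2(\R)$ by
\[\hat{g}_\pm(\xi) = \frac{\chi(4 \xi)}{2} \left( \hat{v}(\xi, 0) \pm \frac{\partial_z \hat{v}(\xi, 0)}{i k \Lambda(\xi)} \right).\]
Since $\hat{v} = \chi(4 \xi) \hat{v} + o(1)$, the variation of constants formula gives
\begin{equation}\label{eq_decomposition}
\hat{v} = e^{i k z \Lambda} \hat{g}_+ + e^{- i k z \Lambda} \hat{g}_- + o(1) \quad \text{in } L^2.
\end{equation}
For $\vert \xi \vert \leq \frac12$, the inner product of the two exponentials in $L^2(\vert z \vert \leq \frac15)$ is $O(k^{-1})$. Hence $g_\pm$ is bounded in $L^2$, and $\xi \hat{g}_\pm$ tends to zero. The traces of $v$ and $\partial_z v$ on $z = 0$ are $O(k^2)$ in $L^2$, and they are supported in $\vert q \vert \leq \delta / 4$. The multipliers which define $g_\pm$ are smooth, so their kernels decay faster than any power of $k$ away from the diagonal. We have obtained
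\begin{equation}\label{eq_g_localized}
\Vert \xi \hat{g}_\pm \Vert \longrightarrow 0, \qquad \Vert g_\pm - \chi(2 q / \delta) g_\pm \Vert \longrightarrow 0.
\end{equation}

\paragraph{Step 2: Testing against the point sources.} Take $\sigma = 0$. Let $g$ be a bounded sequence in $L^2(\R)$, and set $G = \chi(2 q / \delta) g$. For fixed $z > 0$, (\ref{eq_def_W}) is the convolution of $G$ with a kernel whose phase is $\phi = \sqrt{q^2 + z^2}$. The function $q \mapsto \phi - q \xi$ is stationary where $p = \xi$. There $\phi = z / \Lambda(\xi)$, and the second derivative is $\Lambda(\xi)^2 / \phi$. With $c = \sqrt{2 \pi} e^{i \pi / 4}$, the stationary phase formula gives
\[\widehat{\mathcal{W} g}(\xi, z) = \left( c \, \Lambda^{-\frac12} \chi\left( \frac{\xi}{r_{j_1}} \right) \psi\left( \frac{z}{\Lambda} \right) e^{i k z \Lambda} + O(k^{-1}) \right) \hat{G}(\xi),\]
uniformly in $\xi$ and $z$. Both sides vanish unless $0.04 \leq z \leq 0.1$. In particular $\Vert \mathcal{W} g \Vert \lesssim \Vert g \Vert$.

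We pair this expression with (\ref{eq_decomposition}). The contribution of $g_-$ is $O(k^{-1})$, by an integration by parts in $z$. Using (\ref{eq_g_localized}), one finds
\begin{equation}\label{eq_pairing}
\langle u, \mathcal{W} g \rangle = \overline{c} \int \Lambda^{\frac12} \chi\left( \frac{\xi}{r_{j_1}} \right) \hat{g}_+ \, \overline{\hat{G}} \, \mathrm{d}\xi + o(1) = \overline{c} \, \langle g_+, g \rangle + o(1).
\end{equation}

\paragraph{Step 3: There is no energy in the corridor.} Fix $n_2 \geq n_1$, and set $n_3 = \lfloor (\log k)^{5/6} \rfloor$. Since $\log(1 / \lambda_n) \asymp n^{3/2}$, one has, for large $k$,
\begin{equation}\label{eq_n3}
K_{n_3}^2 \lambda_{n_3, 0} \leq k^{-2}, \qquad n_3 \, k^{-\frac12} e^{C n_3} \longrightarrow 0.
\end{equation}
Set
\[\Sigma_\sigma = \bigcup_{n = n_2}^{n_3} I_{n, \sigma}, \qquad \epsilon(n_2) = \sum_{n \geq n_2} n^2 K_n^{-\frac12},\]
and define $g$ by $\hat{g} = \mathbf{1}_{\Sigma_0} \hat{g}_+$. Apply Theorem \ref{thm_escape} to the part of $g$ in each $I_{n, 0}$, and sum over $n$. By (\ref{eq_n3}), this gives
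\[\Vert \mathcal{U} \mathcal{W} g \Vert_{L^2(\Omega \setminus B_0)} \leq C \epsilon(n_2) + o(1),\]
with $C$ independent of $n_2$. Moreover, $\mathcal{U} \mathcal{W} g$ is bounded in $L^2(\Omega)$, and $\mathcal{U} u - u$ tends to zero because $(\Delta + k^2) u = o(k)$. By (\ref{eq_concentration}),
\[\vert \langle u, \mathcal{W} g \rangle \vert = \vert \langle u, \mathcal{U} \mathcal{W} g \rangle \vert + o(1) \leq C \epsilon(n_2) + o(1).\]
Together with (\ref{eq_pairing}), this proves
\begin{equation}\label{eq_small}
\limsup \Vert \hat{g}_\pm \Vert^2_{L^2(\Sigma_\sigma)} \leq C \epsilon(n_2)
\end{equation}
for the sign $+$ and $\sigma = 0$.

The other three cases follow by symmetry. The sequence $\overline{u}$ is also a $Z$-sequence, for which $\overline{g_-}$ takes the place of $g_+$, and $\Sigma_\sigma$ is symmetric about $0$. This gives the sign $-$. For $\sigma = 1$, we repeat the argument in $\Omega_1$. This changes $z$ into $-z$ and exchanges $g_+$ and $g_-$.

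By Lemma \ref{lem_interlacing} and (\ref{eq_n3}), the complement of $\Sigma_0 \cup \Sigma_1$ is contained in
\[\left\{ \vert \xi \vert \geq K_{n_2}^{-2} \lambda_{n_2 - 1, 0} \right\} \cup \left\{ \vert \xi \vert \leq k^{-2} \right\}.\]
On the first set, $\hat{g}_\pm$ tends to zero in $L^2$, by (\ref{eq_g_localized}). The same is true on the second set, since the Fourier transform of $\chi(2q/\delta) g_\pm$ is $O(k^{1/2})$ in $L^\infty$. Hence (\ref{eq_small}) gives $\limsup \Vert g_\pm \Vert^2 \leq 2 C \epsilon(n_2)$. As $n_2$ is arbitrary, $g_\pm$ tends to zero. By (\ref{eq_decomposition}), $u$ tends to zero in $L^2(\mathcal{R})$.

\paragraph{Step 4: There is no energy in the two halves.} By Step 3 and Lemma \ref{lem_measure}, $k^{-1} \nabla u$ also tends to zero in $L^2(\mathcal{R} \cap \{\vert z \vert \leq \frac{1}{10}\})$. The function $v = \eta(10 z) u$, supported in $\overline{\Omega_0}$, therefore satisfies $(\Delta + k^2) v = o(k)$. In addition, $k^{-1} \partial_\nu v$ tends to zero in $L^2_\mathrm{loc}(\partial \Omega \setminus Z_0)$.

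We apply (\ref{eq_rellich}) twice. First, let $Y$ be the constant upward unit normal to the graph of $L'_{j_0}$. Then
\[\int_{\partial \Omega} (Y \cdot \nu) \vert \partial_\nu v \vert^2 = o(k^2).\]
One has $Y \cdot \nu = 0$ on the boundary segment centred at $E$. Near $Z_0 \setminus \{E\}$, one has $Y \cdot \nu \leq - \frac12$, since the floor is almost horizontal and $\nu(A)$ is close to $-(1, 1)/\sqrt{2}$. Hence $k^{-1} \partial_\nu v$ tends to zero in $L^2$ on the complement of that segment. Second, take $Y = X - E$, which is also tangent to the segment. Then
\[2 k^2 \Vert v \Vert^2 = \int_{\partial \Omega} (Y \cdot \nu) \vert \partial_\nu v \vert^2 + o(k^2) = o(k^2).\]
The same argument applies in $\Omega_1$. Thus $u$ tends to zero in $L^2(\Omega)$, which contradicts $\Vert u \Vert = 1$. This proves Theorem \ref{thm_main} for $d = 2$.

\subsection{Higher dimensions}

Let $\Omega$, $\gamma$, $Z$ and $\Gamma$ be given by the planar case, and consider $d \geq 3$. Let $\rho$ be a smooth defining function of $\Omega$, negative exactly in $\Omega$. Let $h$ be a smooth function with $h = 0$ on $[0, 1]$, $h' > 0$ on $(1, \infty)$, and $h \to \infty$ at infinity. The set
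\[\widetilde{\Omega} = \left\{ (X, X') \in \R^2 \times \R^{d-2}, \ \rho(X) + h(\vert X' \vert) < 0 \right\}\]
is a smooth bounded connected domain, which coincides with $\Omega \times \R^{d-2}$ for $\vert X' \vert < 1$. The curve $(\gamma, 0)$ is a periodic generalized ray, and it meets the boundary along $\widetilde{Z} = Z \times \{0\}$. By Lemma \ref{lem_reduction}, it suffices to rule out a $\widetilde{Z}$-sequence $u$.

All $\widetilde{Z}$-chords lie in $\{X' = 0\}$. By Lemma \ref{lem_measure}, the function $v = \chi(4 \vert X' \vert) u$ satisfies, on $\Omega \times \R^{d-2}$,
\[\Vert v \Vert \longrightarrow 1, \qquad \Vert (\Delta + k^2) v \Vert = o(k), \qquad \Vert \partial_\nu v \Vert_{L^2(\Gamma \times \R^{d-2})} = o(k).\]
In particular $\Vert \nabla v \Vert^2 - k^2 \Vert v \Vert^2 = o(k)$. The field $Y = (0, X')$ is tangent to the boundary on the support of $v$, so (\ref{eq_rellich}) gives $\Vert \nabla_{X'} v \Vert = o(k)$. Take the usual Fourier transform in $X'$, with dual variable $\xi'$. The part of $v$ with $\vert \xi' \vert \geq k/2$ tends to zero, by the last bound. For $\vert \xi' \vert \leq k/2$, apply (\ref{eq_resolvent}) in $\Omega$ with the frequency $\sqrt{k^2 - \vert \xi' \vert^2}$, take the square, and integrate in $\xi'$. This shows that the remaining part of $v$ also tends to zero, a contradiction. The proof of Theorem \ref{thm_main} is complete.

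\subsection{Other levels of regularity}

We prove Corollary \ref{cor_main}. For one equation, Theorem 4 of \cite{Perrin} states the following: $H^0$-observability for a weight $\Theta^1$ implies $H^s$-observability for $\Theta^1$ if $s > 0$, and $H^s$-observability for any weight which does not vanish on $\supp \Theta^1$ if $s < 0$. Choose $\Theta^1$ and $\Theta$ with compact support in $(0, T + 2) \times (\partial \Omega \setminus \gamma(\R))$, such that $\Theta^1 = 1$ on $[1, T + 1] \times \overline{\Gamma}$ and $\Theta = 1$ on $\supp \Theta^1$. By Theorem \ref{thm_main}, $H^0$-observability holds for both weights, and \emph{(i)} follows.

Let $u$ be as in \emph{(ii)}. Its Neumann trace is smooth near $\R \times \overline{\Gamma}$. For $l \geq 0$, the convolutions in time of $\partial_t^l u$ with a sequence of mollifiers are solutions of finite energy, whose Neumann traces are bounded in $L^2((0, T) \times \Gamma)$. By observability, their energies are bounded. Hence $\partial_t^l u$ has finite energy for all $l$. The data of $u$ thus belong to every $\mathcal{K}^{s+1} \times \mathcal{K}^s$, and $u$ is smooth.

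\appendix

\section{Internal observation and stabilization}

\begin{thm}\label{thm_internal}
Let $\Omega$, $\gamma$ and $\Gamma$ be given by Theorem \ref{thm_main}, and let $\mathcal{O}$ be any open neighbourhood of $\overline{\Gamma}$ in $\overline{\Omega}$. There exists $T' > 0$ such that the solutions of (\ref{eq_wave}) satisfy
\[\Vert (u^0, u^1) \Vert_{H_0^1 \times L^2} \lesssim \Vert \partial_t u \Vert_{L^2((0, T') \times \mathcal{O})}.\]
If $a \in \mathscr{C}^\infty(\overline{\Omega})$ is nonnegative, and positive on $\overline{\Gamma}$, then the energy of the solutions of $\partial_t^2 u - \Delta u + a \partial_t u = 0$ with the Dirichlet condition decays at a uniform exponential rate.
\end{thm}

Both $\mathcal{O}$ and the support of $a$ can be chosen at a positive distance from $\gamma(\R)$.

\begin{proof}
If the estimate fails for all $T'$, Theorem \ref{thm_RTTT} gives a sequence $u_m \in \mathcal{E}(k_m, \frac1m)$, with $k_m$ bounded from below, such that $\Vert u \Vert = 1$ and $\Vert \sqrt{-\Delta} u \Vert_{L^2(\mathcal{O})} = o(k)$. As $\Vert \sqrt{-\Delta} u - k u \Vert \leq \frac1m$, the sequence $u$ tends to zero in $L^2(\mathcal{O})$. Multiply $(\Delta + k^2) u = o(k)$ by $\varphi \overline{u}$, where $\varphi$ is a cut-off supported in $\mathcal{O}$, and integrate by parts. This shows that $k^{-1} \nabla u$ tends to zero in $L^2$ on compact subsets of $\mathcal{O}$. Apply (\ref{eq_rellich}) with a field $Y$ supported in $\mathcal{O}$, such that $Y \cdot \nu \geq 0$ on $\partial \Omega$ and $Y \cdot \nu = 1$ on $\Gamma$. One obtains $\Vert \partial_\nu u \Vert_{L^2(\Gamma)} = o(k)$, which contradicts (\ref{eq_resolvent}).

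By \cite{Haraux}, uniform exponential decay is equivalent to the bound $\Vert (u^0, u^1) \Vert_{H_0^1 \times L^2} \lesssim \Vert a^{1/2} \partial_t u \Vert_{L^2((0, T') \times \Omega)}$ for the solutions of (\ref{eq_wave}), for some $T'$. This follows from the first part, with a set $\mathcal{O}$ on which $a$ is bounded from below.
\end{proof}

\section{Proof of the lemmas of Section 1}

\subsection{Proof of Lemma \ref{lem_reduction}}

Set $\Gamma_m = \{X \in \partial \Omega, \ \dist(X, Z) > \frac1m\}$, and assume that observability for $(\Gamma_m, T)$ fails for all $m$ and $T$. By Theorem \ref{thm_RTTT}, there exists $u_m \in \mathcal{E}(k_m, \frac1m)$ such that $\Vert u_m \Vert = 1$ and $\Vert \partial_\nu u_m \Vert_{L^2(\Gamma_m)} \leq k_m / m$. As there is no $Z$-sequence, a subsequence of $(k_m)$ is bounded. Along a further subsequence, $u_m$ belongs to a fixed eigenspace, and converges to an eigenfunction $u \neq 0$ with $\partial_\nu u = 0$ on $\partial \Omega \setminus Z$. Near a point of this set, the extension of $u$ by zero solves a Helmholtz equation, so it is analytic and vanishes. Since $\Omega$ is connected, $u = 0$, a contradiction.

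\subsection{Proof of Lemma \ref{lem_measure}}

Set $f = (\Delta + k^2) u$. Both $u$ and $f$ belong to $\mathcal{E}(k, 1)$, so elliptic regularity gives $\Vert u \Vert_{H^l} = O(k^l)$ and $\Vert f \Vert_{H^l} = o(k^{l+1})$ for all $l \geq 0$.

\paragraph{Step 1: Traces.} We prove that, for every multi-index $\alpha$,
\begin{equation}\label{eq_traces}
\Vert \partial^\alpha u \Vert_{L^2(\partial \Omega)} = O(k^{\vert \alpha \vert}).
\end{equation}
Let $V$ be a product of $l$ vector fields tangent to $\partial \Omega$. Then $Vu$ vanishes on the boundary, and $(\Delta + k^2) V u = O(k^{l+1})$. Identity (\ref{eq_rellich}), with $Y = \nu$ on $\partial \Omega$, gives $\Vert \partial_\nu V u \Vert_{L^2(\partial \Omega)} = O(k^{l+1})$. By induction on $l$, this bounds the derivatives of $u$ which contain at most one normal derivative. The others are expressed by means of the equation, and the trace of $\partial^\alpha f$ is $O(k^{\vert \alpha \vert + 2})$ by the trace theorem. This gives (\ref{eq_traces}).

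\paragraph{Step 2: The measure.} An underline denotes the extension by zero to $\R^d$. Let $\mu$ be a semiclassical measure of $\underline{u}$ at the scale $1/k$ (see Chapter 5 of \cite{Zworski}). As $\underline{u}$ is supported in $\overline{\Omega}$ and $k^{-1} \nabla \underline{u}$ is bounded in $L^2$, $\mu$ is a probability measure on $\overline{\Omega} \times \R^d$. By the jump formula and (\ref{eq_traces}), the difference
\[(D/k)^\alpha \underline{u} - \underline{(D/k)^\alpha u}\]
is a sum of terms $k^{-1} (D/k)^{\alpha'} (w \, \delta_{\partial \Omega})$, with $w$ bounded in $L^2(\partial \Omega)$. For $\varphi \in \mathscr{C}_\mathrm{c}^\infty(\R^d)$, the image of such a term under $\varphi(D/k)$ is $O(k^{-1/2})$ in $L^2$, by duality with the inequality $\Vert v \Vert_{L^2(\partial \Omega)}^2 \lesssim \Vert v \Vert \Vert v \Vert_{H^1}$. Hence $\varphi(D/k) (\vert D/k \vert^2 - 1) \underline{u}$ tends to zero, and $\mu$ is supported in $\{\vert \xi \vert = 1\}$. If $\varphi = 1$ near the unit sphere, then $\underline{u} - \varphi(D/k) \underline{u}$ tends to zero in $L^2$. For $a \in \mathscr{C}_\mathrm{c}^\infty(\R^d)$, one obtains
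\begin{equation}\label{eq_polynomial}
\left\langle a \, (D/k)^\alpha u, u \right\rangle_{L^2(\Omega)} = \left\langle a \, \varphi(D/k) (D/k)^\alpha \underline{u}, \underline{u} \right\rangle_{L^2(\R^d)} + o(1) \longrightarrow \int a(X) \xi^\alpha \, \mathrm{d}\mu.
\end{equation}
This gives the two limits of the lemma, the second one after an integration by parts.

\paragraph{Step 3: Propagation outside $Z$.} Take $a \in \mathscr{C}_\mathrm{c}^\infty(\R^d \setminus Z)$, and set $\mathsf{B} = a \, (D/k)^\alpha$. Green's formula gives
\[\langle [\Delta, \mathsf{B}] u, u \rangle = \langle \mathsf{B} u, f \rangle - \langle \mathsf{B} f, u \rangle - \int_{\partial \Omega} \mathsf{B} u \, \partial_\nu \overline{u}.\]
The right-hand side is $o(k)$, by (\ref{eq_traces}) and the definition of a $Z$-sequence. Dividing by $k$ and using (\ref{eq_polynomial}), one finds
\[\int (\xi \cdot \nabla a) \, \xi^\alpha \, \mathrm{d}\mu = 0.\]
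Polynomials are dense in $\mathscr{C}^0(\mathbb{S}^{d-1})$, so $\xi \cdot \nabla_X \mu = 0$ on $(\R^d \setminus Z) \times \mathbb{S}^{d-1}$. Consequently, if $(X, \xi) \in \supp \mu$ and $X \notin Z$, then $(X + t \xi, \xi)$ stays in $\supp \mu$ until $X + t \xi$ reaches $Z$, for both signs of $t$. Since $\supp \mu$ lies over the bounded set $\overline{\Omega}$, it does reach $Z$ in both directions, and the segment so obtained is a $Z$-chord.

\begin{thebibliography}{99}

\bibitem{AA} S. Aubry and G. Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. \emph{Physica D} 43 (1990), 199--219.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.} 30 (1992), 1024--1065.

\bibitem{BDL1} N. Burq, B. Dehman and J. Le Rousseau. Measure and continuous vector field at a boundary I: propagation equations and wave observability. arXiv:2407.02255.

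\bibitem{BDL2} N. Burq, B. Dehman and J. Le Rousseau. Measure and continuous vector field at a boundary II: geodesics and support propagation. arXiv:2407.02259.

\bibitem{BG} N. Burq and P. G\'erard. Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 325 (1997), 749--752.

\bibitem{CM} N. Chernov and R. Markarian. \emph{Chaotic billiards}. American Mathematical Society, 2006.

\bibitem{CLW} Y. Cui, C. Laurent and Z. Wang. On the observability inequality of coupled wave equations: the case without boundary. \emph{ESAIM Control Optim. Calc. Var.} 26 (2020). arXiv:1810.00512.

\bibitem{GL} P. G\'erard and \'E. Leichtnam. Ergodic properties of eigenfunctions for the Dirichlet problem. \emph{Duke Math. J.} 71 (1993), 559--607.

\bibitem{Haraux} A. Haraux. Une remarque sur la stabilisation de certains syst\`emes du deuxi\`eme ordre en temps. \emph{Portugal. Math.} 46 (1989), 245--258.

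\bibitem{Hormander} L. H\"ormander. \emph{The analysis of linear partial differential operators III}. Springer, 1985.

\bibitem{HX} B. Huang and S. Xiang. Observable symmetry for spacetime observability of wave equations on the interval. arXiv:2609.27507.

\bibitem{LLT} I. Lasiecka, J.-L. Lions and R. Triggiani. Nonhomogeneous boundary value problems for second order hyperbolic operators. \emph{J. Math. Pures Appl.} 65 (1986), 149--192.

\bibitem{LLTT} J. Le Rousseau, G. Lebeau, P. Terpolilli and E. Tr\'elat. Geometric control condition for the wave equation with a time-dependent observation domain. \emph{Anal. PDE} 10 (2017), 983--1015.

\bibitem{LLZ} Z. Liao, Q. L\"u and X. Zhang. Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk. arXiv:2610.25327.

\bibitem{MS} R. B. Melrose and J. Sj\"ostrand. Singularities of boundary value problems. I, II. \emph{Comm. Pure Appl. Math.} 31 (1978), 593--617, and 35 (1982), 129--168.

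\bibitem{Perrin} T. Perrin. Change of regularity in controllability and observability of systems of wave equations. arXiv:2312.06311.

\bibitem{RTTT} K. Ramdani, T. Takahashi, G. Tenenbaum and M. Tucsnak. A spectral approach for the exact observability of infinite-dimensional systems with skew-adjoint generator. \emph{J. Funct. Anal.} 226 (2005), 193--229.

\bibitem{Zworski} M. Zworski. \emph{Semiclassical analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
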